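# Sample Complexity of Optimal Transport Cost Estimation on Large Alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the optimal transport cost between two unknown distributions on $k$ points, for a known ground cost with values in $[0,1]$. The plugin estimator needs $O(k)$ samples at fixed accuracy. For the discrete metric, polynomial approximation reduces this to order $k/\ln k$. We show that for general costs the possible saving is an *iterated logarithm*. For every $r$, accuracy $\varepsilon\le c^r$ requires $c^rk/(\varepsilon^2\ln^{(r)}k)$ samples, even if the cost is a Euclidean distance and one distribution is known. Conversely, for large $k$, $k/\ln^{(r)}k$ samples suffice for every cost, with $r=O(\varepsilon^{-5})$. This determines exactly when consistent estimation from $n$ samples is possible: $k/n$ must eventually lie below every fixed iterate of $\ln k$. The lower bound extends to estimating maximum matching size from random edges.

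## I. Introduction

Consider distributions $P=(p_1,\dots,p_k)$ and $Q=(q_1,\dots,q_k)$ on $[k]=\{1,\dots,k\}$, and a known cost $d:[k]^2\to[0,1]$. Their optimal transport cost is
$$
\theta(P,Q;d)=\min\Big\{\sum_{i,j}d(i,j)x_{ij}:\ x\ge0,\ \sum_jx_{ij}=p_i,\ \sum_ix_{ij}=q_j\Big\}.
$$
If $d$ is a metric, this is the earth mover's distance, or 1-Wasserstein distance. We call $d$ *Euclidean* if $d(i,j)=\|\xi_i-\xi_j\|_2$ for some vectors $\xi_1,\dots,\xi_k$.

An estimator $\hat\theta$ receives $n$ independent samples from each distribution. It may be randomized and may depend on $d$. The *sample complexity* $n^*(k,\varepsilon)$ is the least $n\ge1$ such that every cost $d$ admits an estimator with
$$
\sup_{P,Q}\Pr\{|\hat\theta-\theta(P,Q;d)|>\varepsilon\}\le1/3 .
$$
Define $n^*_{\rm E}(k,\varepsilon)\le n^*(k,\varepsilon)$ in the same way, but with $d$ Euclidean and $Q$ given to the estimator. The minimax risk is
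$$
R^*(n,k)=\sup_d\,\inf_{\hat\theta}\,\sup_{P,Q}\mathbb E|\hat\theta-\theta(P,Q;d)|.
$$
We ask how small $n$ can be, relative to $k$, while $R^*(n,k)\to0$.

**Notations.** Put $\ln^{(0)}x=x$ and $\ln^{(r+1)}x=\max\{1,\ln(\ln^{(r)}x)\}$. Let $\ln^*x$ be the least $r$ with $\ln^{(r)}x\le1$, and let $\exp^{(r)}$ be the $r$-fold exponential. We write $x_+=\max\{x,0\}$, and TV for total variation distance. Unspecified constants are universal.

### A. Related Work

Since $\theta$ is Lipschitz in $\ell_1$, the plugin estimator gives $n^*(k,\varepsilon)=O(k/\varepsilon^2)$. For several additive functionals, plugin can be improved by a factor $\ln k$. Examples are entropy [1]–[3] and total variation distance [1], [4]. The latter is the transport cost of the discrete metric, so $n^*(k,\varepsilon)=\Omega(k/\ln k)$ for small fixed $\varepsilon$.

Do Ba et al. [5] studied sample-based estimation of the earth mover's distance on cubes and trees. For arbitrary bounded costs, Beretta and Rubinstein [6] gave a subquadratic-time algorithm that uses $\tilde O(k)$ samples. They noted that the total variation bound makes this optimal up to logarithmic factors. To our knowledge, the literature leaves open the gap between $k/\ln k$ and $k$.

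Logarithmic gaps also occur for distributions on a cube of fixed dimension [7]–[9]. That is a different model, and we do not treat it here.

Kapralov et al. [10] considered estimating the maximum matching size of an $m$-edge graph from uniform edge samples. They proved that a constant-factor approximation needs $m^{1-o(1)}$ samples.

### B. Contributions

We show that neither $k/\ln k$ nor $k$ is the correct order, and we find the exact condition for consistency. Table I summarizes the results.

**Table I. Summary of results, for large $k$ and $m$.**

| Question | Earlier bound | This paper |
|---|---|---|
| Necessary samples, small fixed $\varepsilon$ | $\Omega(k/\ln k)$ | $k/\ln^{(r)}k$, $\ r=\Omega(\ln(1/\varepsilon))$ |
| Sufficient samples, fixed $\varepsilon$ | $O(k)$ | $k/\ln^{(r)}k$, $\ r=O(\varepsilon^{-5})$ |
| Consistency | between $n\gg k/\ln k$ and $n\gg k$ | iff $\ln^*k-\ln^*(k/n)\to\infty$ |
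| Necessary edge samples for $(1\pm\varepsilon)$ matching size | $m^{1-o(1)}$ | $\Omega(m/\ln^{(r)}m)$, $\ r=\Omega(\ln(1/\varepsilon))$ |

Both proofs apply polynomial approximation recursively. The lower bound composes moment-matching constructions. Each composition makes two hypotheses exponentially harder to distinguish, and loses only a constant factor in their separation. The estimator composes polynomial estimators on successively larger sparse graphs.

Several ingredients come from earlier work.

- The use of polynomial approximation and moment matching for nonsmooth functionals follows [11], [12], [2], [3].
- Our univariate priors are a variant of Špalek's dual polynomial for OR [13]. We use them to obtain bounded indistinguishability in the sense of [14].
- Our graph adapts the nearly orthogonal directions in the Ruzsa–Szemerédi graphs of Fischer et al. [15]. It uses the set designs of Nisan and Wigderson [16].
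- Estimating an optimum through a local algorithm goes back to Parnas and Ron [17]. Our sparsifier is related to the degree-constrained subgraphs of Bernstein and Stein [18].

## II. Preliminaries

### A. Poisson Sampling and Erasures

A sample of size $\mathrm{Poi}(n)$ from $P$ has independent counts $\mathrm{Poi}(np_i)$. By Chebyshev's inequality, $\Pr\{\mathrm{Poi}(20n)<n\}\le1/18$ for $n\ge1$. Taking the median of independent runs reduces an estimator's failure probability to $1/10$, at a constant-factor cost in samples.

The *$\eta$-erasure* of a random $z\in\{0,1\}^N$ reveals each coordinate independently with probability $\eta$ and hides the others. For priors $\mu_0,\mu_1$ on $z$, let $\mathrm{leak}_\eta(\mu_0,\mu_1)$ be the total variation distance between their $\eta$-erasures.

**Lemma 1.** *Suppose $\mathrm{TV}(K_0,K_1)\le\eta$. Given $z$, observe independent draws from $K_{z_1},\dots,K_{z_N}$. Then the laws of the observation under $\mu_0$ and $\mu_1$ are within $\mathrm{leak}_\eta(\mu_0,\mu_1)$ in total variation.*

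*Proof.* There are distributions $\Xi,\Xi_0,\Xi_1$ with $K_b=(1-\eta)\Xi+\eta\Xi_b$. Hence the observation is a randomized function of the erasure. ∎

### B. Flows and Covers

Let $G$ be a bipartite graph with vertex weights $w\ge0$. For $x\ge0$ on its edges, put $|x|=\sum_ex_e$ and $\ell_v(x)=\sum_{e\ni v}x_e$. Call $x$ a *flow* if $\ell_v(x)\le w_v$ for all $v$.

Let $\nu(G,w)$, or $\nu(G)$, be the largest $|x|$ over flows. It is monotone and 1-Lipschitz in $w$ for the $\ell_1$ norm. By the König–Egerváry theorem, it equals the minimum weight of a vertex cover.

The *slack* of a vertex $v$ in a weighted graph $H$ is
$$
\mathrm{sl}(H,v)=w_v+\nu(H-v)-\nu(H)\ge0 .
$$
A subgraph attached at a single vertex acts only through this slack. The proof is in the Appendix.

**Lemma 2.** *Suppose $G$ and $H$ share only the vertex $v$. Let $G'$ be $G$ with the weight of $v$ replaced by $\mathrm{sl}(H,v)$. Then $\nu(G\cup H)=\nu(H)+\nu(G')$.*

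## III. Main Results

We begin with the lower bound.

**Theorem 1.** *There is $c\in(0,1)$ such that, for all integers $r\ge1$, $k\ge2$ and all $0<\varepsilon\le c^r$,*
$$
n^*_{\rm E}(k,\varepsilon)\ge\frac{c^r\,k}{\varepsilon^2\ln^{(r)}k}.
$$

Changing every distance by at most $\varepsilon/2$ changes $\theta$ by at most $\varepsilon/2$. By the Johnson–Lindenstrauss lemma, the same bound therefore holds at accuracy $\varepsilon/2$ in dimension $O(\varepsilon^{-2}\ln k)$.

The upper bound has the same form and needs no metric assumption.

**Theorem 2.** *There is $C$ such that the following holds. Let $0<\varepsilon\le1/2$ and $r=\lceil C\varepsilon^{-5}\rceil$. If $\ln^{(r)}k\ge C/\varepsilon$, then*
$$
n^*(k,\varepsilon)\le\frac{k}{\ln^{(r)}k}.
$$

Together, the two theorems characterize consistency.

**Corollary 1.** *For a sequence of sample sizes $(n_k)$, the following are equivalent as $k\to\infty$:*

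1. *$R^*(n_k,k)\to0$;*
2. *for every fixed $r$, $n_k\ge k/\ln^{(r)}k$ for all large $k$;*
3. *$\ln^*k-\ln^*(k/n_k)\to\infty$.*

*The criterion is the same for Euclidean costs with $Q$ known.*

*Proof.* Under 1), Markov's inequality gives $n_k\ge n^*_{\rm E}(k,c^r)$ for large $k$. Theorem 1 then gives 2).

Under 2), Theorem 2 gives $n_k/n^*(k,\varepsilon)\to\infty$ for each fixed $\varepsilon$. The median of independent runs, clipped to $[0,1]$, has risk at most $\varepsilon+o(1)$. This gives 1).

Finally, $\ln^*$ is nondecreasing, and $\ln^*(\ln^{(r)}k)=\ln^*k-r$ for $r\le\ln^*k$. Hence 2) and 3) are equivalent. ∎

Taking $r=\ln^*k$ in Theorem 1 shows that plugin is nearly optimal at high accuracy.

**Corollary 2.** *If $0<\varepsilon\le c^{\ln^*k}$, then*
$$
c^{\ln^*k}\,\frac{k}{\varepsilon^2}\le n^*_{\rm E}(k,\varepsilon)\le n^*(k,\varepsilon)=O\Big(\frac k{\varepsilon^2}\Big).
$$

The construction behind Theorem 1 also applies to edge samples.

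**Theorem 3.** *There are $c\in(0,1)$ and $m_*$ such that the following holds for $r\ge1$, $m\ge m_*$ and $\varepsilon\le c^r$. Estimating the maximum matching size of an unknown $m$-edge bipartite graph within a factor $1\pm\varepsilon$, with probability $2/3$, requires at least $cm/\ln^{(r)}m$ independent uniform edge samples.*

## IV. Estimator

Take the complete bipartite graph on two copies of $[k]$. Give it weights $w_u=kp_u$ on the left, weights $w_v=kq_v$ on the right, and profits $\pi_{uv}=1-d(u,v)$. Let $\mathrm{Opt}(w)$ be the maximum of $\sum_e\pi_ex_e$ over flows. Then
$$
\theta=1-\mathrm{Opt}(w)/k,
$$
and Opt is monotone and 1-Lipschitz in $\ell_1$.

A *batch of rate $\lambda$* is a collection of independent counts $\mathrm{Poi}(\lambda w_v)$. It uses $\mathrm{Poi}(\lambda k)$ samples from each distribution.

Let $\delta=1/\lceil200/\varepsilon\rceil$, and let $t\ge1/\delta$ be large. Set
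$$
W_0=2t/\delta^2,\qquad W=W_0+1,\qquad N=\lceil2W/\delta^2\rceil,\qquad T=73\delta^{-5}.
$$
We use one batch of rate $1/t$, followed by $TN+T+1$ batches of rate $\lambda=1/(t(TN+T+1))$. The total rate is $2/t$.

Choose a large constant $C_1$ so that $m_0=(t/\delta)^{C_1}$ exceeds $1/\lambda$, $W$, $2N$ and $100T$. Put $m_{i+1}=\exp^{(3)}(m_i)$.

### A. Removing Heavy Vertices

Let $\hat w_v$ be $t$ times the count of $v$ in the first batch.

- If $\hat w_v>W_0$, replace $v$ by $\lceil\hat w_v/W_0\rceil$ copies. Each has the known weight $\delta+\hat w_v/\lceil\hat w_v/W_0\rceil$.
- Otherwise, give $v$ the unknown weight $\delta+\min\{w_v,W_0\}$.

Let $K$ be the new number of vertices, and let $\omega\in[\delta,W]^K$ be the new weight vector. It remains to estimate $\mathrm{Opt}(\omega)$.

### B. Polynomial Estimators for Local Functions

**Definition 1.** A family $(f_\alpha)$ of known functions of $\omega$ is *$m$-local* if:

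- each member takes values in $[-m,m]$ and is $m$-Lipschitz in the supremum norm;
- each member uses at most $m$ coordinates;
- each coordinate is used by at most $m$ members.

**Lemma 3.** *Let $m\ge m_0$ and let $(f_\alpha)$ be $m$-local. One batch of rate $\lambda$ yields estimators with*
$$
|\mathbb E\hat f_\alpha-f_\alpha(\omega)|\le1/m,\qquad|\hat f_\alpha|\le\exp(m^{20}).
$$
*The sum of any $h$ of them has variance at most $hm^2\exp(2m^{20})$.*

The proof is in Section VII.

### C. Sparsification

This subroutine takes a known bipartite graph $G$ and an $m$-local family of vertex weights $a_v\in[\delta^2,W]$. Put $\Delta=\lceil\exp(3m^{20})\rceil$ and $\beta=W\Delta$. All vertices start active. In phase $j=1,\dots,N$:

1. Among unused edges between active vertices, choose a maximal set $H_j$ of maximum degree at most $\Delta$.
2. Using a fresh batch and Lemma 3, estimate $D_j(v)=\sum_{u:uv\in H_j}a_u$ by $\hat D_j(v)=\sum_{u:uv\in H_j}\hat a_u$.
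3. Deactivate each $v$ with $\sum_{j'\le j}\hat D_{j'}(v)\ge2\beta$.

The output is $H=\bigcup_jH_j$. Its maximum degree is at most $N\Delta\le\exp(m^{21})$.

### D. Penalized Ascent

Define $\psi$ by $\psi(0)=0$ and $\psi'(s)=\min\{1,(s-1)_+/\delta\}$. For $x\ge0$, let
$$
\Phi(x)=\sum_v\Phi_v(x),\qquad \Phi_v(x)=\frac12\sum_{e\ni v}\pi_ex_e-\omega_v\,\psi\Big(\frac{\ell_v(x)}{\omega_v}\Big).
$$
This function is concave. With prices $y_v=\psi'(\ell_v(x)/\omega_v)\in[0,1]$, its gradient is $g_{uv}=\pi_{uv}-y_u-y_v$. Write $g^-=(-g)_+$.

Let $G$ be the known graph on the pairs $(v,j)$, $0\le j\le1/\delta$, in which vertices $(u,j)$ and $(v,j')$ on opposite sides are adjacent if $\pi_{uv}\ge(j+j'+3)\delta$. The functions $\varphi_j(y)=(1-|y/\delta-j|)_+$ sum to one on $[0,1]$.

Start from $x^0=0$. Step $i=0,\dots,T-1$ uses the prices and gradient at $x^i$:

1. Set $a_{(v,j)}=\omega_v\varphi_j(y_v)$. Sparsify $G$ with weights $a+\delta^2$ and $m=m_i$, obtaining $H$.
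2. Properly color the edges of the bipartite graph $H$, using as many colors as its maximum degree. Starting from the weights $a$, process the colors in order. Each edge receives the smaller residual weight of its endpoints, which is then subtracted from both.
3. Sum the resulting flow over the labels $j,j'$ to obtain $z_{uv}$. Set
$$
x^{i+1}_e=x^i_e+\rho\big(z_e-\tfrac12x^i_eg^-_e\big),\qquad\rho=\delta^3/12 .
$$

The numerical values of $x^i$ are never observed. Once the graphs $H$ are chosen, $x^i$ is a known *function* of $\omega$, and this is all that Lemma 3 requires.

For each $i\le T$, apply Lemma 3 with a fresh batch and $m=m_i$ to the family $(\Phi_v(x^i))_v$. Let $\hat\Phi_i$ be the sum of the estimates. The output is
$$
\hat\theta=1-\frac1k\max_{i\le T}\hat\Phi_i .
$$

## V. Upper Bound Analysis

### A. Preprocessing and Locality

**Lemma 4.** *With probability at least $0.9-2t/k$,*
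$$
2k\le K\le3k,\qquad\Omega:=\sum_v\omega_v\le3K,\qquad|\mathrm{Opt}(\omega)-\mathrm{Opt}(w)|\le23\delta k .
$$

*Proof.* Splitting a vertex does not change Opt. Before $\delta$ is added, the weight of $v$ changes by at most
$$
|\hat w_v-w_v|\,\mathbf 1\{\max(\hat w_v,w_v)>W_0\}.
$$
We have $\operatorname{Var}\hat w_v=tw_v$. If $w_v\ge W_0/2$, the expected change is at most $\sqrt{tw_v}\le\delta w_v$. Otherwise the indicator forces $|\hat w_v-w_v|\ge W_0/2$, so the expected change is at most $2tw_v/W_0\le\delta w_v$.

By Markov's inequality, the total change is at most $20\delta k$ with probability at least $0.9$. By Chebyshev's inequality, $\sum_v\hat w_v\le3k$ except with probability $2t/k$. On these events $K\le3k$ and $\Omega\le5k+\delta K\le3K$. Adding $\delta$ to each weight changes Opt by at most $3\delta k$. ∎

**Lemma 5.** *For every $\omega$ and every choice of the graphs $H$:*

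1. *each $z$ satisfies $\ell_v(z)\le\omega_v$ and is supported on edges with $g_e\ge\delta$;*
2. *$x^i\ge0$ and $\ell_v(x^i)\le2\omega_v$;*
3. *$x^i$ is supported on a known graph of maximum degree at most $m_i$, and the families $x^i$, $y$, $a+\delta^2$ and $(\Phi_v(x^i))_v$ are $m_i$-local.*

*Proof.* The load bound in 1) follows from $\sum_ja_{(v,j)}=\omega_v$. If $a_{(v,j)}>0$, then $|y_v-j\delta|<\delta$. So an edge of $G$ with positive flow has $g_{uv}\ge3\delta-2\delta=\delta$.

For 2), nonnegativity follows from $g^-\le2$. If $y_v=1$, all edges at $v$ have $g_e\le0$, so its load does not increase. If $y_v<1$, its load is below $(1+\delta)\omega_v$ and increases by at most $\rho\omega_v$.

We prove 3) by induction, the case $i=0$ being immediate. Suppose a new family is computed from an $m$-local family by $M$-Lipschitz operations with at most $M$ arguments, and each old member is used at most $M$ times. Then the new family is $Mm$-local, provided its values are bounded by $Mm$.

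Put $D=\exp(m_i^{21})$. Processing one color replaces residuals $(b_u,b_v)$ by $((b_u-b_v)_+,(b_v-b_u)_+)$ along a matching. This is such an operation with $M=2$, and there are at most $D$ colors.

The flow $z$, the vector $x^{i+1}$, and the new loads, prices, weights and terms $\Phi_v$ need a bounded number of further operations. In each of them $M$ and the range are polynomial in $D$, because $\delta\le\omega_v\le W$ and 2) holds. The resulting locality parameter is $2^{O(D)}\le\exp^{(3)}(m_i)$. The degree of the support increases by at most $2D/\delta$. ∎

### B. Accuracy of Sparsification

**Lemma 6.** *Suppose the subroutine of Section IV-C is run with $m\ge m_0$ on a graph with $K'$ vertices. With probability at least $1-1/m$,*
$$
\nu(G,a)\le9\nu(H,a)+K'/m .
$$

*Proof.* Call $v$ *good* if $|\hat D_j(v)-D_j(v)|\le\beta/N$ in every phase. Let $B$ be the set of the other vertices.

Given the earlier batches, $H_j$ is fixed, and the bias of $\hat D_j(v)$ is at most $\Delta/m\le\beta/(2N)$. Lemma 3 and Chebyshev's inequality give
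$$
\Pr\{v\in B\}\le\frac{4N^3m^2\exp(2m^{20})}{\Delta}\le e^{-m}.
$$
Since $(N+1)W\le m^2$, Markov's inequality gives $(N+1)W|B|\le K'/m$ with probability at least $1-1/m$.

Put $D(v)=\sum_jD_j(v)$. A good vertex has $D(v)\le4\beta$: its true total is below $3\beta$ before its last active phase, and one phase adds at most $\beta$. Hence $x_{uv}=a_ua_v/(4\beta)$, placed on the edges of $H$ between good vertices, is a flow. Counting the edges at $B$ separately,
$$
\sum_{v\text{ good}}\frac{a_vD(v)}{\beta}\le8\nu(H,a)+NW|B|.\tag{1}
$$

Let $Z=B\cup\{v\text{ good}:D(v)\ge\beta\}$. We claim that $Z$ covers $G\setminus H$. Take an edge of $G\setminus H$ with good endpoints. An endpoint that was deactivated has $D(v)\ge\beta$. If both stayed active, maximality shows that in every phase one of them had degree $\Delta$. Then one endpoint has $D(v)\ge\delta^2N\Delta/2\ge\beta$. This proves the claim.

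By (1),
$$
\nu(G,a)\le\nu(H,a)+\sum_{v\in Z}a_v\le9\nu(H,a)+(N+1)W|B|.\qquad∎
$$

### C. Overall Error

**Lemma 7.** *Suppose the conclusion of Lemma 4 holds, and that of Lemma 6 holds at every step. Then*
$$
\big|\max_{i\le T}\Phi(x^i)-\mathrm{Opt}(\omega)\big|\le56\delta K .
$$

*Proof.* We have $\psi(s)\ge(s-1)_+-\delta$. The Lipschitz property of Opt gives
$$
\sum_e\pi_ex_e\le\mathrm{Opt}(\omega)+\sum_v(\ell_v(x)-\omega_v)_+ .
$$
Thus $\Phi(x)\le\mathrm{Opt}(\omega)+3\delta K$ for every $x\ge0$.

For the other direction, fix a step and write $x=x^i$. Put
$$
\Gamma=\delta|z|+\tfrac12\sum_ex_e(g_e^-)^2 .
$$
The greedy flow saturates an endpoint of every edge of $H$, so $\nu(H,a)\le2|z|$. The graph $G$ has $K'\le2K/\delta$ vertices. Lemma 6 for the weights $a+\delta^2$ therefore gives
$$
\nu(G,a)\le9\nu(H,a)+10\delta^2K'\le18|z|+20\delta K .
$$

Let $x^*$ be an optimal flow, so that $\Phi(x^*)=\mathrm{Opt}(\omega)$. Split each $x^*_{uv}$ with $g_{uv}\ge5\delta$ in the proportions $\varphi_j(y_u)\varphi_{j'}(y_v)$. The result is a flow in $(G,a)$. Hence these edges carry at most $\nu(G,a)$ in total.

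By concavity and the inequality $g^-\le\delta/2+(g^-)^2/(2\delta)$,
$$
\begin{aligned}
\mathrm{Opt}(\omega)-\Phi(x)&\le\sum_eg_e(x_e^*-x_e)\\
&\le6\delta\Omega+\nu(G,a)+\frac1{2\delta}\sum_ex_e(g_e^-)^2\le38\delta K+\frac{18\Gamma}\delta .
\end{aligned}
$$
If the left side exceeds $56\delta K$, then $\Gamma\ge\delta^2K$.

The update direction has inner product at least $\Gamma$ with $g$, and its load at $v$ lies in $[-2\omega_v,\omega_v]$. Since $\psi'$ is $1/\delta$-Lipschitz, such a step satisfies
$$
\Phi(x^{i+1})-\Phi(x^i)\ge\rho\Gamma-2\rho^2\Omega/\delta\ge\delta^5K/24 .
$$
But $\Phi(x^0)=0$ and $\Phi(x^T)\le|x^T|\le3K$. So this cannot happen at all $T=73\delta^{-5}$ steps. ∎

*Proof of Theorem 2.* Let $s=\ln^{(r)}k$ and $t=4s$. For $C$ large enough, we have $t\ge1/\delta$, $m_0\le e^t$, $t\le e^s$ and $r\ge3T+5$. Therefore
$$
m_{T+1}=\exp^{(3T+3)}(m_0)\le\exp^{(r)}(s)=k\le K .
$$
By Lemmas 3 and 5, $\hat\Phi_i$ has bias at most $\delta K/2$ and variance at most $Km_i^2\exp(2m_i^{20})$. As $K\ge m_{i+1}$, it is within $\delta K$ of $\Phi(x^i)$ except with probability $1/m_i$.

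Each distribution is sampled $\mathrm{Poi}(2k/t)$ times. This exceeds $4k/t=k/s$ with probability at most $t/(2k)$, in which case we stop and output zero.

The total failure probability is at most $0.1+3t/k+(2T+1)/m_0<1/3$. Outside these failures, Lemmas 4 and 7 give
$$
|\hat\theta-\theta|\le23\delta+57\delta K/k\le194\delta\le\varepsilon.\qquad∎
$$

## VI. Lower Bound Analysis

### A. A Gadget from Moment Matching

We start from two univariate priors, constructed in Section VII.

**Lemma 8.** *There is $C_0\ge1$ such that, for every $L\ge2$, there are random variables $X_0,X_1$ on $\{0,\dots,L^2\}$ with equal moments of orders $1,\dots,L$ and*
$$
\mathbb EX_0=\mathbb EX_1\le C_0,\qquad\Pr\{X_0=0\}\ge1/C_0,\qquad\Pr\{X_1=0\}=0 .
$$

These priors hide whether a sparse random set is empty. For a recursion, the hidden effect must be a constant fraction of the *number of hidden bits*. The next lemma achieves this. Fix a power of two $\gamma\le1/(4C_0)$, and put $\kappa=\gamma^2$.

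**Lemma 9.** *For every large even $\ell$ there is a bipartite graph $F$, called a gadget, whose sides are the children $\mathcal C$ and the parents $\mathcal P$. It satisfies $|\mathcal P|=\gamma|\mathcal C|$ and $|\mathcal C|\le\exp(1024\ell^9)$. There are also two priors, indexed by $b\in\{0,1\}$, on $\zeta\in\{0,1\}^{\mathcal C}$ such that:*

1. *the priors agree on every set of at most $L=2^{\ell/2}$ coordinates;*
2. *if parents have weight one and children have weights $\zeta$, then $\mathbb E_1\nu(F,\zeta)-\mathbb E_0\nu(F,\zeta)\ge\kappa|\mathcal C|$.*

*Moreover, the vertices can be represented by unit vectors such that a parent and a child have inner product $1/\sqrt2$ if adjacent, and at most $1/(2\sqrt2)$ otherwise.*

*Proof.* **The graph.** Put $Y=2^\ell=L^2$, and choose a prime $s\in[16\ell^4,32\ell^4]$. For $h\in[\gamma Y]$, let $S_h\subset\mathbb F_s^2$ be the graphs of distinct polynomials of degree less than $\ell$. Each has $s$ points, and any two share fewer than $\ell$ points.

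The children are all binary matrices $y$ with rows indexed by $\mathbb F_s^2$ and with $\ell$ columns. Thus $|\mathcal C|=2^{\ell s^2}$. For each $h$, there is one parent for each coset of the subspace
$$
V_h=\{\mathbf 1_{S_h}\sigma^{\mathsf T}:\sigma\in\mathbb F_2^\ell\}.
$$
This parent is adjacent to the $Y$ children in its coset. Hence $|\mathcal P|=\gamma|\mathcal C|$.

Let the *label* $\chi_h(y)\in\mathbb F_2^\ell$ list the majorities of the columns of $y$ over the rows $S_h$. Since $s$ is odd,
$$
\chi_h(y+\mathbf 1_{S_h}\sigma^{\mathsf T})=\chi_h(y)+\sigma .
$$
So $\chi_h$ is a bijection on each coset of $V_h$.

Now let $h'\ne h$. Flipping a column on $S_h$ changes its majority on $S_{h'}$ only if the number of ones there is within $\ell$ of $s/2$. For a uniform column, this has probability at most $2\ell/\sqrt s\le1/(2\ell)$. The columns are independent. Hence a uniform coset $O$ of $V_h$ satisfies
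$$
\mathbb E\,|\chi_{h'}(O)|\le\big(1+1/(2\ell)\big)^\ell\le2.\tag{2}
$$

**The priors.** Under prior $b$, draw independent sets $I_h\subset\mathbb F_2^\ell$. The size of $I_h$ has the law of $X_b$, and $I_h$ is uniform given its size. Set $\zeta_y=1$ if and only if $\chi_h(y)\in I_h$ for some $h$.

Given $|I_h|$, the probability that $I_h$ contains $j$ specified labels is a polynomial of degree $j$ in $|I_h|$. By Lemma 8 and inclusion–exclusion, any $L$ membership indicators of $I_h$ have the same law under both priors. Any $L$ children involve at most $L$ labels for each $h$. This proves 1).

**The separation.** Under prior 1, choose $\sigma_h$ uniformly from the nonempty set $I_h$. These labels are independent and uniform. Match each child $y$ with $\chi_h(y)=\sigma_h$ for some $h$ to its parent in one such group $h$. A parent has exactly one child with label $\sigma_h$, so this is a matching. Thus
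$$
\mathbb E_1\nu\ge|\mathcal C|\big(1-(1-1/Y)^{\gamma Y}\big)\ge|\mathcal P|(1-\gamma/2).
$$

Under prior 0, $I_h$ is empty with probability at least $1/C_0\ge4\gamma$. Condition on this event. Each other $I_{h'}$ contains a given label with probability at most $C_0/Y$. By (2), a uniform parent in group $h$ has a neighbor of positive weight with probability at most $\gamma Y\cdot2C_0/Y\le1/2$. Hence $\mathbb E_0\nu\le|\mathcal P|(1-2\gamma)$, and 2) follows.

**The vectors.** Take orthonormal vectors $e_{\sigma,v}$, indexed by $\sigma\in\mathbb F_2^\ell$ and binary columns $v$. Represent the child $y$ and the parent $p+V_h$ by
$$
\frac1{\sqrt Y}\sum_\sigma e_{\sigma,y\sigma}
\qquad\text{and}\qquad
\frac1{\sqrt{2Y}}\sum_\sigma\big(e_{\sigma,p\sigma}+e_{\sigma,p\sigma+\mathbf 1_{S_h}}\big).
$$
Their inner product is $1/\sqrt2$ times the fraction of $\sigma$ with $(y+p)\sigma\in\{0,\mathbf 1_{S_h}\}$. These $\sigma$ form a subspace. It is the whole space exactly when $y\in p+V_h$, and otherwise contains at most half of all $\sigma$. ∎

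### B. Recursive Amplification

**Definition 2.** A *switch* of depth $j$, with $N$ inputs and amplitude $u$, consists of a bipartite graph $H$, a root $o$, and priors $\mu_0,\mu_1$ on $z\in\{0,1\}^N$, such that:

- the $N$ input vertices lie on one side and have weights $z_1,\dots,z_N$;
- the other vertices have fixed positive integer weights, of total at most $jN$;
- $u$ is an integer with $(\kappa/8)^jN\le u\le N$;
- $\mathrm{sl}(H,o)=bu$ almost surely under $\mu_b$.

Its *$\eta$-leak* is $\mathrm{leak}_\eta(\mu_0,\mu_1)$.

A single input vertex with $z=b$ is a switch of depth zero. Its $\eta$-leak is $\eta$.

**Lemma 10.** *There is $A_*>1$ such that the following holds for $A\ge A_*$. Given a switch of depth $j$ with $N$ inputs and $\eta$-leak at most $\exp(-A^{10})$, there is a switch of depth $j+1$ with at most $N\exp(A^{10})$ inputs and $\eta$-leak at most $\exp(-(e^A)^{10})$.*

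*Proof.* Apply Lemma 9 with $\ell=2\lceil15A\rceil$, and take $J=L^2$ disjoint copies of the gadget. For large $A_*$,
$$
J|\mathcal C|\le\exp(A^{10}-1).\tag{3}
$$

Draw the vectors $\zeta$ of the copies independently from prior $b$. Let $S$ be the sum of their values $\nu(F,\zeta)$. Put
$$
g=\lfloor\kappa J|\mathcal C|/4\rfloor\ge\kappa J|\mathcal C|/8,\qquad\tau=\lceil\mathbb E_0S\rceil+g .
$$
Then $\mathbb E_1S\ge\tau+2g$. Condition prior 0 on $S\le\tau$, and prior 1 on $S\ge\tau+g$. By Hoeffding's inequality, each discarded event has probability at most $\exp(-\kappa^2J/32)$.

**Construction.** Replace each child $y$ by the root of its own copy of the given switch. Given $\zeta$, draw the inputs of these copies independently from $\mu_{\zeta_y}$. Give every parent weight $u$.

Add a *collector* of weight $u(J|\mathcal P|-\tau)$, adjacent to all parents. This weight is positive because $\tau<\mathbb E_1S\le J|\mathcal P|$. Finally, add a new root of weight $ug$, adjacent only to the collector.

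The graph is bipartite, and its $N'=J|\mathcal C|N$ inputs lie on one side. The new vertices have total weight at most $2uJ|\mathcal P|\le N'$. So the total fixed weight is at most $(j+1)N'$.

**Slack.** By Lemma 2, we may compute slacks with each inner switch replaced by a child of weight $u\zeta_y$. Omit the new root for the moment. A cover contains either the collector or all parents, so the minimum cover has weight
$$
u\min\{J|\mathcal P|-\tau+S,\ J|\mathcal P|\}.
$$
The collector therefore has slack $u(S-\tau)_+$. By Lemma 2 again, the new root has slack $u(g-(S-\tau)_+)_+$.

This equals $ug$ under prior 0 and zero under prior 1. We exchange the names of the priors and take $u'=ug$. Then $(\kappa/8)^{j+1}N'\le u'\le N'$.

**Leak.** Let $\lambda=\exp(-A^{10})$. By Lemma 1, the new $\eta$-leak is at most the $\lambda$-leak of the two priors on the vectors $\zeta$.

Before conditioning, the erasures of one gadget have the same law whenever at most $L$ children are revealed. By (3), more than $L$ are revealed with probability at most $(|\mathcal C|\lambda)^{L+1}\le e^{-L}$. Hence the new leak is at most
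$$
Je^{-L}+2\exp(-\kappa^2J/32)\le e^{-L/2}\le\exp(-e^{10A}).
$$
The last step uses $L\ge2^{15A}\ge2e^{10A}$. ∎

**Lemma 11.** *There are $k_0$ and $c_1>0$ such that, for $k\ge k_0$ and $r\ge1$, there are $\eta\in(0,1)$ and a switch with*
$$
\eta^2\ge\frac{c_1}{\ln^{(r)}k},\qquad1\le j\le\min\{r+1,\ln^*k\},\qquad N\le\sqrt k,\qquad\eta\text{-leak}\le k^{-2}.
$$

*Proof.* Let $j\le r+1$ be the largest integer with $A_0:=\ln^{(j)}(\tfrac12\ln k)\ge A_*$. For large $k_0$, we have $1\le j\le\ln^*k$. Put $\eta=\exp(-A_0^{10})$ and $A_{i+1}=e^{A_i}$, so that $A_j=\frac12\ln k$.

Apply Lemma 10 $j$ times, starting from the switch of depth zero. We may assume $A+A^{10}\le e^A$ for $A\ge A_*$. By induction, the switch of depth $i$ has at most $e^{A_i}$ inputs and leak at most $\exp(-A_i^{10})$. This gives the last two bounds.

If $j=r+1$, then $A_0\le\ln^{(r+2)}k$. Otherwise $A_0<e^{A_*}$. Since $\exp(2(\ln^{(2)}x)^{10})=O(x)$ for $x\ge1$, both cases give $\eta^{-2}=O(\ln^{(r)}k)$. ∎

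### C. Euclidean Realization

Call a bipartite graph *admissible* if its edges are the union of subgraphs, called pieces, such that:

- every piece is a star or a gadget;
- every vertex lies in at most two pieces;
- two vertices on opposite sides lie together in at most one piece.

The switches above are admissible. Their pieces are the gadgets and the stars centered at the collectors. They remain admissible if we attach one pendant edge to each input, delete the edge at the root, add isolated vertices, or take disjoint unions.

**Lemma 12.** *There is $c_2>0$ with the following property. Add one extra point to each side of an admissible graph $G$. For weights $w$ with side totals $w_L,w_R$, and for $Z\ge w_L+w_R$, let $P$ and $Q$ equal $w/Z$ on the left and right sides respectively. Put the remaining mass on the extra points. There is a Euclidean cost $d$, depending only on $G$, such that*
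$$
\theta(P,Q;d)=f(w_L,w_R,Z)-c_2\,\nu(G,w)/Z ,
$$
*where $f$ does not depend on $G$.*

*Proof.* A star has a representation as in Lemma 9: use $e_0$ for the center and $(e_0+e_i)/\sqrt2$ for the leaves. Represent all pieces in mutually orthogonal spaces. Give each vertex the sum of its two vectors divided by $\sqrt2$, using new orthogonal unit vectors in place of missing pieces.

These are unit vectors. Across the bipartition, adjacent pairs have inner product $1/(2\sqrt2)$, and other pairs have inner product at most $1/(4\sqrt2)$. The corresponding distances are $d_1$ and at least $d_2$, where
$$
d_1=\sqrt{2-1/\sqrt2}<d_2=\sqrt{2-1/(2\sqrt2)} .
$$

Place the extra points at $\pm\alpha e$, for a new orthogonal unit vector $e$. Choose $\alpha\in(0,1)$ with $2\sqrt{1+\alpha^2}-2\alpha=d_2$. All distances are at most two, and we let $d$ be half the distance.

A transport plan, scaled by $Z$, is determined by its part $x$ between the vertices of $G$. This part can be any flow on the complete bipartite graph with weights $w$. The plan sends mass $w_L+w_R-2|x|$ over distance $\sqrt{1+\alpha^2}$, and mass $Z-w_L-w_R+|x|$ over distance $2\alpha$. Its cost is therefore
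$$
f(w_L,w_R,Z)-\frac1{2Z}\sum_{u,v}x_{uv}\big(d_2-2d(u,v)\big).
$$
The coefficient of $x_{uv}$ in the sum is $d_2-d_1$ on edges and is nonpositive elsewhere. The claim follows with $c_2=(d_2-d_1)/2$. ∎

### D. Proofs of Theorems 1 and 3

*Proof of Theorem 1.* For $k<k_0$, use two points at distance one and a point mass $Q$. The task is then to estimate a Bernoulli mean, which needs $\Omega(\varepsilon^{-2})$ samples. This suffices when $c$ is small.

Let $k\ge k_0$. Take $B=\lfloor k/((j+4)N)\rfloor$ disjoint copies of the switch in Lemma 11. Under hypothesis $b$, draw their inputs independently from $\mu_b$. Put $Z=(j+4)BN$. For large $k_0$, we have $k/2\le Z\le k$.

Let $\delta\in(0,1]$ be chosen below, and modify the graph as follows:

- multiply all fixed weights by $\delta$;
- give input $i$ the weight $1+\delta z_i$ and a new pendant neighbor of weight one;
- add an isolated vertex $i'$ on the same side as $i$, of weight $1+\delta(1-z_i)$.

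The side totals do not depend on $z$, and their sum is at most $Z$. Call this graph $G$. Let $G^\circ$ be $G$ without the edges at the $B$ roots.

Lemma 12 gives Euclidean costs $d$ and $d^\circ$ on at most $(j+3)BN+2\le k$ points. We pad with points of zero mass. The distributions $P_z$ and $Q$ are the same for both costs. With the inputs on the left, $Q$ does not depend on $z$.

**Separation.** In its pendant edge, input $i$ has slack $\delta z_i$. By Lemma 2, under hypothesis $b$,
$$
\theta(P_z,Q;d^\circ)-\theta(P_z,Q;d)=\frac{c_2\,\delta B}{Z}\,(w_o-bu),
$$
where $w_o$ is the known unscaled weight of the root. Since $j\le r+1$, the two possible values differ by
$$
\frac{c_2\,\delta u}{(j+4)N}\ge\delta c_3^r
$$
for a constant $c_3>0$. Choose $\delta=5\varepsilon/c_3^r$, which is at most one if $c\le c_3/5$. Then $\varepsilon$-accurate estimates of both transport costs determine $b$.

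Let $n=n^*_{\rm E}(k,\varepsilon)$. By Section II-A, a Poisson sample from $P_z$ of mean size $n'=O(n)$ gives a test for $b$. Its error under each hypothesis is at most $1/10+1/10+1/18<0.26$.

**Indistinguishability.** Only the counts at $i$ and $i'$ depend on $z_i$. We use $\mathrm{KL}(\mathrm{Poi}(a)\|\mathrm{Poi}(a'))\le(a-a')^2/a'$ and Pinsker's inequality. They show that the two laws of this pair of counts are within $\delta\sqrt{n'/Z}$ in total variation.

Suppose this is at most $\eta$. By Lemma 1, the two hypotheses are then within $Bk^{-2}\le1/k$. The errors of any test sum to at least $1-1/k$, which is a contradiction. Hence
$$
n'>\frac{\eta^2Z}{\delta^2}\ge\frac{c_1c_3^{2r}\,k}{50\,\varepsilon^2\ln^{(r)}k}.
$$
Taking $c$ small enough completes the proof. ∎

*Proof of Theorem 3.* Take one switch $H$ from Lemma 11 with $k=\lfloor\sqrt m\rfloor$. Replace each fixed vertex of weight $w$ by $w$ copies with the same neighbors, and keep one vertex for each input. The resulting simple graph has at most $(j+1)^2N^2\le m/2$ edges for large $m$.

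Add a separate star. For each input $i$, add one hidden edge. This edge is pendant at $i$ if $z_i=0$, and belongs to the star if $z_i=1$. Add fixed star edges until there are $m$ edges in all. Form a second graph by replacing the edges at the copies of the root with further fixed star edges.

By Lemma 2, the matching sizes of the two graphs are
$$
1+|\{i:z_i=0\}|+\nu(H,z)\qquad\text{and}\qquad1+|\{i:z_i=0\}|+\nu(H-o,z).
$$
Both are at most $(j+3)N$, and their difference is $w_o-bu$. If $\varepsilon\le c^r$ with $c$ small, estimates of both within a factor $1\pm\varepsilon$ determine $b$.

A Poisson edge sample of mean size $n'$ reveals each $z_i$ independently with probability at most $n'/m$. The hidden edges are the same in both graphs, and samples of the fixed edges can be simulated. As in the previous proof, a successful test forces
$$
n'>\eta m\ge c_1m/\ln^{(r)}m .\qquad∎
$$

## VII. Analyses on Polynomial Approximation

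*Proof of Lemma 3.* Thin the batch to rate $1/m$, and substitute the known coordinates of $\omega$. An unknown coordinate is $\delta+\min\{w_v,W_0\}$. Since $W_0\le m$, it is an $em$-Lipschitz function of $\xi_v=e^{-w_v/m}\in[0,1]$. Thus $f_\alpha$ is an $em^2$-Lipschitz function of at most $m$ variables $\xi_v$.

Take its tensor Bernstein polynomial of degree $D=9m^8$ in each variable. The uniform error is at most $em^3/(2\sqrt D)\le1/(2m)$. The absolute values of its monomial coefficients sum to at most $m3^{Dm}$.

It remains to estimate $e^{-a\mu}$ from $X\sim\mathrm{Poi}(\mu)$, for $1\le a\le D$, uniformly over $\mu\ge0$. We use the Laguerre polynomials $L_j(x)=\sum_i\binom ji(-x)^i/i!$. They satisfy [19, (5.1.9) and (7.21.3)]
$$
\sum_{j\ge0}z^jL_j(x)=\frac{e^{-xz/(1-z)}}{1-z}\quad(|z|<1),\qquad|L_j(x)|\le e^{x/2}\quad(x\ge0).
$$
Put $z=(a-1)/(a+1)\le1-1/D$ and $J=3D^2m$. Define
$$
h_a(X)=(1-z)\sum_{j<J}z^j\binom jX(-2)^X,\qquad h_0=1 .
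$$
We have $\mathbb E\big[\binom jX(-2)^X\big]=e^{-\mu}L_j(2\mu)\in[-1,1]$. Consequently,
$$
|\mathbb Eh_a(X)-e^{-a\mu}|\le z^J\le e^{-3Dm},\qquad|\mathbb Eh_a(X)|\le1,\qquad|h_a|\le3^J .
$$

Replace each monomial $\prod_v\xi_v^{a_v}$ by $\prod_vh_{a_v}(X_v)$, where $X_v$ is the count at $v$. By independence, the additional bias is at most $m^23^{Dm}e^{-3Dm}\le1/(2m)$. The estimator is bounded by $m3^{(D+J)m}\le\exp(m^{20})$.

Each estimator shares a count with at most $m^2$ estimators, including itself. This gives the variance bound. ∎

*Proof of Lemma 8.* Let $\mathcal Z=\{2,3\}\cup\{1^2,\dots,L^2\}$. Define
$$
\alpha_0=1,\qquad\alpha_z=-\prod_{z'\in\mathcal Z\setminus\{z\}}\frac{z'}{z'-z}\quad(z\in\mathcal Z).
$$
By Lagrange interpolation at zero, $\sum_z\alpha_zp(z)=0$ for every polynomial $p$ of degree at most $L+1$. For $z=j^2$,
$$
|\alpha_{j^2}|=\frac{6}{|j^2-2|\,|j^2-3|}\cdot\frac{2(L!)^2}{(L-j)!\,(L+j)!}\le\frac{12}{|j^2-2|\,|j^2-3|}.
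$$
Also $|\alpha_2|,|\alpha_3|\le3\prod_{j\ge2}(1-3/j^2)^{-1}<\infty$. Hence $\sum_z(1+z)|\alpha_z|\le C_0$ for a constant $C_0$.

The positive and negative parts of $\alpha$ have the same total mass, which lies in $[1,C_0]$. Normalize them to obtain the laws of $X_0$ and $X_1$, respectively. ∎

## VIII. Conclusion

For optimal transport on $k$ points at a small fixed accuracy, the best saving over the plugin estimator lies between two iterated logarithms of $k$. Consistent estimation is possible exactly when $\ln^*k-\ln^*(k/n)\to\infty$, both for arbitrary bounded costs and for Euclidean distances.

We have not determined how the number of iterations depends on the accuracy. Our bounds are $\Omega(\ln(1/\varepsilon))$ and $O(\varepsilon^{-5})$. The constants are also very large, so the estimator establishes an asymptotic limit and is not a practical procedure.

## Appendix: Proof of Lemma 2

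Let $a=w_v+\nu(H-v)$ be the minimum weight of a cover of $H$ that contains $v$. Let $a'$ be the minimum weight of one that avoids $v$. Then $\nu(H)=\min\{a,a'\}$ and $\mathrm{sl}(H,v)=a-\nu(H)$.

Let $b=\nu(G-v)$, and let $b'\ge b$ be the minimum weight of a cover of $G$ that avoids $v$. Splitting according to whether the cover contains $v$,
$$
\begin{aligned}
\nu(G\cup H)&=\min\{a+b,\ a'+b'\}=\min\{a+b,\ \nu(H)+b'\}\\
&=\nu(H)+\min\{\mathrm{sl}(H,v)+b,\ b'\}=\nu(H)+\nu(G').
\end{aligned}
$$
The second equality uses $a+b'\ge a+b$. ∎
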